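\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\Sp}{\mathcal S}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}

\title[Groupoid $C^*$-algebras do not form a Borel class]{Twisted groupoid $C^*$-algebras do not form a Borel class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the separable $C^*$-algebras which are reduced $C^*$-algebras of twisted Hausdorff étale groupoids form a complete analytic set. Hence no Borel criterion decides whether a $C^*$-algebra has a groupoid model. There is also no such criterion for untwisted, full, non-Hausdorff or non-étale models, for models up to stable isomorphism, or for the existence of a Cartan subalgebra. On an explicit family of algebras, each given by finitely many integers, the problem is algorithmically undecidable.

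The proof attaches $C^*$-algebras to a vector bundle in such a way that any groupoid model, whatever its isotropy, produces a splitting into line bundles.

We also examine the sparsity obstruction that excludes $B(H)$. Every separable quasidiagonal $C^*$-algebra embeds into a reduced étale groupoid $C^*$-algebra, and a von Neumann algebra does so exactly when it is finite of type~I.
\end{abstract}

\maketitle

\section{Introduction}

Twisted étale groupoids give coordinates for a large part of the theory of $C^*$-algebras. Every separable $C^*$-algebra with a Cartan subalgebra has such a model \cite{Ren08}, and so does every classifiable simple $C^*$-algebra \cite{Li}; see \cite{ES,IR} for recent refinements.

The basic problem is to decide which $C^*$-algebras have a model. Buss and Sims \cite{BS} found an obstruction in the untwisted case. Buss, Garcia and Pacheco \cite{BGP} proved that $B(H)$ has no twisted model when $H$ is infinite-dimensional, and they treat other von Neumann algebras in \cite{BGP2}. In \cite{BGP} they ask about separable algebras, and about full, non-étale and non-Hausdorff models. Beyond individual examples, one would like a criterion: a list of obstructions whose vanishing guarantees a model.

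We show that no such criterion exists. Separable $C^*$-algebras are parametrized by a Polish space, on which $K$-theory, traces, the Cuntz semigroup and the first-order theory are computed by Borel maps \cite{FTT,FTT2}. A set is \emph{complete analytic} if it is analytic and every analytic set is its preimage under a Borel map.

\begin{theorem}\label{thm:main}
The set of separable $C^*$-algebras that are isomorphic to $C_r^*(G,\Sigma)$, for some twist $\Sigma$ over a locally compact Hausdorff étale groupoid $G$, is complete analytic. In particular, it is not Borel, and its complement is not analytic.
\end{theorem}

So no Borel condition on countably many Borel invariants characterizes groupoid $C^*$-algebras. Nor can the absence of a model always be certified by exhibiting a countable object that satisfies a Borel condition. A characterization must quantify over an infinite auxiliary structure, as the one in \cite{BCLM} does.

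The lower bound does not depend on the precise notion of model. Recall that a tree on $\N$ is \emph{ill-founded} if it has an infinite branch, and that the ill-founded trees form a complete analytic set \cite[27.1]{Kechris}.

\begin{theorem}\label{thm:trees}
There are Borel maps $T\mapsto S_T$ and $T\mapsto A_T$ from trees on $\N$ to separable type~I $C^*$-algebras, with $S_T$ subhomogeneous and $A_T$ unital, such that the following hold.
\begin{enumerate}[label=\rm(\alph*)]
\item If $T$ is ill-founded, then each of $S_T$ and $A_T$ is of the form $C^*(G)=C_r^*(G)$ for a second countable principal Hausdorff étale groupoid $G$.
\item If $T$ is well-founded, then $S_T$ is not even a quotient of the full $C^*$-algebra of a twisted étale groupoid, Hausdorff or not.
\item If $T$ is well-founded, then $A_T$ is not stably isomorphic to the full or reduced $C^*$-algebra of a twisted Hausdorff étale groupoid. Nor is it isomorphic to the full or reduced $C^*$-algebra of a twisted locally compact Hausdorff groupoid with a Haar system.
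\end{enumerate}
\end{theorem}

Hence a class is never Borel if it contains the algebras of the groupoids in (a) and is contained in one of the classes named in (b) or (c). This applies to untwisted models, and to the existence of a Cartan subalgebra or of a $C^*$-diagonal.

The problem remains unsolvable for algebras given by finite data.

\begin{theorem}\label{thm:undecidable}
From an integer polynomial $P$ one can effectively construct a finite $4$-dimensional CW complex $X$ and a vector bundle $W$ over $X$ with the following property. The subhomogeneous algebra $S(X,W)$ of Section~\ref{sec:regular} is a twisted étale groupoid $C^*$-algebra if and only if $P$ has an integer zero. Consequently, no algorithm decides which of these algebras have a groupoid model.
\end{theorem}

The argument has three steps:
\begin{enumerate}[label=\rm(\arabic*)]
\item attach to a rank two bundle $W$ an algebra that has a model exactly when $W$ splits;
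\item attach to $W$ a second algebra, with matrix blocks of rapidly growing size, for which the Plancherel formula controls the isotropy of every stable model;
\item encode trees and Diophantine equations in splitting problems.
\end{enumerate}
Li and Renault \cite{LR} used bundles to obstruct Cartan subalgebras of homogeneous algebras, and this is the starting point of step~(1). Our bundles for trees are in the spirit of phantom maps \cite{McG}. Encoding quadratic equations in attaching maps is an idea from \cite{CKMVW}.

Finally, we return to the method of \cite{BGP}. Its last step approximates operators by sparse matrices. This property passes to subalgebras, and the next theorem shows what it can and cannot detect.

\begin{theorem}\label{thm:embedding}
Every separable quasidiagonal $C^*$-algebra embeds into $C_r^*(G)$ for a principal Hausdorff étale groupoid $G$. A von Neumann algebra embeds, as a $C^*$-algebra, into the reduced $C^*$-algebra of a twisted Hausdorff étale groupoid if and only if it is finite of type~I.
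\end{theorem}

The embeddings need not be unital. Thus $B(H)$ is not even a subalgebra of a reduced étale groupoid $C^*$-algebra, whereas $\prod_nM_n(\C)$ is one. The closest earlier results concern uniform Roe algebras of uniformly locally finite metric spaces \cite{BBFVW,Ozawa}. Ozawa proved that $\prod_nM_n(\C)$ embeds into none of those.

Our examples are not simple, and we do not settle the analogue of Theorem~\ref{thm:main} for simple algebras. We also do not know whether every separable $C^*$-algebra has an embedding as in Theorem~\ref{thm:embedding}.

\section{Regular subalgebras and splitting}\label{sec:regular}

Unit spaces of groupoids are always locally compact and Hausdorff. In this section and in Section~\ref{sec:stable}, $X$ is a nonempty second countable locally compact Hausdorff space which is simply connected and locally path connected. Thus every covering space of $X$ is trivial. Let $W$ be a Hermitian vector bundle of rank two over $X$. We say that $W$ \emph{splits} if it is a direct sum of two line bundles, which can then be taken orthogonal.

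Put $Z=X\times\N$, let $Z^+=Z\cup\{\infty\}$ be its one-point compactification, and pull $W$ back to $Z$. A compact subset of $Z$ misses $X\times\{j\}$ for all large $j$.

Let $p$ be the projection of $W\oplus\C$ onto the trivial summand. Inside the algebra of bounded sections of $\End(W\oplus\C)$, define
\[
S(X,W):=\Gamma_0\bigl(Z,\End(W\oplus\C)\bigr)+\C p.
\]
Its irreducible representations are the three-dimensional evaluations $\pi_z$, $z\in Z$, and a character $\chi$ with $\chi(p)=1$.

\begin{proposition}\label{prop:S}
The following are equivalent for $S=S(X,W)$.
\begin{enumerate}[label=\rm(\alph*)]
\item $W$ splits.
\item $S$ has a Cartan subalgebra.
\item $S\cong C_r^*(G,\Sigma)$ for a twisted Hausdorff étale groupoid.
\item $S$ is a quotient of $C^*(G,\Sigma)$ for a twisted étale groupoid, not necessarily Hausdorff.
\end{enumerate}
If $W$ is trivial, then $S\cong C_r^*(G)$ for a second countable principal Hausdorff étale groupoid $G$.
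\end{proposition}

\begin{proof}
Assume (a), so that $W\oplus\C$ is an orthogonal sum of three line bundles. The diagonal elements of $S$ form a maximal abelian subalgebra containing an approximate unit. Compression to the diagonal is a faithful conditional expectation. Sections with a single nonzero matrix entry are normalizers, and they span $S$. This proves (b). Renault's theorem \cite{Ren08} gives (b)$\Rightarrow$(c), and (c)$\Rightarrow$(d) is clear.

Assume (d), and let $D\subseteq S$ be the image of $C_0(G^{(0)})$. It contains an approximate unit, and its normalizers span a dense subspace of $S$. Hence $\pi_z(D)$ is a unital abelian subalgebra of $M_3(\C)$ whose normalizers span $M_3(\C)$.

Let $q,q'$ be minimal projections of $\pi_z(D)$. Choose a normalizer $n$ with $v=q'nq\neq0$. Then $v^*v\in\C q$ and $vv^*\in\C q'$, so $q$ and $q'$ have the same rank. Therefore $\pi_z(D)$ is either $\C1$ or maximal abelian.

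Choose $d=d^*\in D$ with $\chi(d)=1$. Then $d-p$ vanishes at infinity, so there is $j$ such that
\[
\|\pi_z(d)-p\|<\tfrac14\qquad(z\in X\times\{j\}).
\]
For these $z$, the algebra $\pi_z(D)$ is not scalar and is thus maximal abelian. Its minimal projections vary continuously. Indeed, near $z_0$ they are the spectral projections of $\pi_z(d_0)$, where $d_0=d_0^*\in D$ has simple spectrum at $z_0$. So they form a three-sheeted covering of $X$, which is trivial, and $W\oplus\C=L_1\oplus L_2\oplus L_3$.

The spectral projection of $\pi_z(d)$ for $(\frac12,\infty)$ is a continuous section of this covering, say the projection onto $L_3$. It lies within $\frac12$ of $p$. Hence $1-p$ maps $L_1\oplus L_2$ isomorphically onto $W$, which proves (a).

Finally, suppose that $W$ is trivial. Let $G$ be the product of the space $Z$ with the pair groupoid on $\{1,2,3\}$, together with one extra unit that compactifies $Z\times\{(3,3)\}$. Then $C_c(G)$ is a dense subalgebra of $S$, and its regular representations are the $\pi_z$ and $\chi$. So $S\cong C_r^*(G)$.
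\end{proof}

The algebra $S(X,W)$ is always stably isomorphic to its full corner $C(Z^+)$. Stable models therefore require a different construction, and a closer look at isotropy.

\section{Completions and isotropy}

In this section and the next, groupoids are Hausdorff. We regard elements of $C_c(G,\Sigma)$ as sections of the line bundle associated with $\Sigma$. A \emph{completion} of $(G,\Sigma)$ is the completion of $C_c(G,\Sigma)$ in a $C^*$-norm that dominates the reduced norm. The full and reduced algebras are examples.

We begin with a fact that is probably folklore.

\begin{lemma}\label{lem:unital}
Let $G$ be a locally compact groupoid with a Haar system. If $(G,\Sigma)$ has a unital completion $B$, then $G$ is étale, and $B$ is isomorphic to a completion for the counting measures.
\end{lemma}

\begin{proof}
The reduced algebra is unital. Choose $f\in C_c(G,\Sigma)$ with $\|1-f\|_r<\frac12$. Then $\|\lambda_u(f)\xi\|\ge\frac12\|\xi\|$ in every regular representation $\lambda_u$.

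Suppose that a unit $x$ is a limit of non-units. Let $c$ be a continuous section of modulus one near $x$ with $c(x)=1$. Given $\delta>0$, compactness gives a small relatively compact open neighbourhood $U$ of $x$ such that
\[
|f(\alpha\beta^{-1})c(\beta)-f(\alpha)|\le\delta
\qquad(\beta\in U,\ s(\alpha)=s(\beta)).
\]
There is a non-unit $\gamma\in U$ with $u=s(\gamma)\in U$. Thus $U\cap s^{-1}(u)$ has at least two points. Haar measures have full support, so this set carries a function $h$ with $\|h\|_2=1$ and integral zero. Then $\lambda_u(f)(hc)$ is bounded pointwise by $\delta\|h\|_1$ and is supported in $(\supp f)\overline U$. The Haar measures of a fixed compact set are uniformly bounded. Hence $\|\lambda_u(f)(hc)\|\le C\delta$ with $C$ independent of $\delta$, a contradiction.

So $G^{(0)}$ is open. By \cite[I.2.7 and I.2.8]{Ren80}, $G$ is étale. The Haar system gives $\gamma$ the mass $w(s(\gamma))$ for a continuous function $w>0$. Multiplication by $(w\circ r\cdot w\circ s)^{1/2}$ identifies the convolution algebra and its regular representations with those for the counting measures.
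\end{proof}

Now let $G$ be étale and let $B$ be a completion. Put $D=C_0(G^{(0)})$ and let $E:B\to D$ be the canonical expectation. For a representation $\pi$ of $B$ on $H_\pi$ and a unit $y$, set
\[
H_{\pi,y}:=\{\xi\in H_\pi:\pi(d)\xi=d(y)\xi\text{ for all }d\in D\}.
\]
We say that $\pi$ \emph{lies over} $y$ if $H_{\pi,y}\ne0$, and write $O_\pi$ for the set of such $y$.

Let $f$ be supported in an open bisection and let $\xi\in H_{\pi,y}$. Then $\pi(f)\xi=0$ unless the bisection contains an arrow $\gamma$ with source $y$. In that case $\pi(f)\xi$ belongs to $H_{\pi,r(\gamma)}$, has norm $|f(\gamma)|\|\xi\|$, and depends only on $f(\gamma)$. Thus each unit vector in the line over $\gamma$ defines a unitary
\begin{equation}\label{eq:arrow}
H_{\pi,s(\gamma)}\to H_{\pi,r(\gamma)},
\end{equation}
compatibly with products and adjoints. In particular, the twisted isotropy group $(G(y),\Sigma(y))$ has a representation $\pi^y$ on $H_{\pi,y}$. For $f\in C_c(G,\Sigma)$, the compression of $\pi(f)$ to $H_{\pi,y}$ is $\pi^y(f|_{G(y)})$.

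\begin{lemma}\label{lem:isotropy}
Suppose that $\pi(B)=\K(H_\pi)$ for every irreducible representation $\pi$ of $B$. Then the following hold for every such $\pi$ and every unit $y$.
\begin{enumerate}[label=\rm(\alph*)]
\item $O_\pi$ is an orbit, and it meets each compact set in a finite set. The space $H_\pi$ is the direct sum of the spaces $H_{\pi,x}$, $x\in O_\pi$, which have a common finite dimension $e(\pi)$.
\item The map $\sigma\mapsto\sigma^y$ is a bijection from the classes of irreducible representations lying over $y$ onto those of $C_r^*(G(y),\Sigma(y))$.
\item If $b\ge0$ and $E(b)(y)=0$, then $\pi(b)$ vanishes on $H_{\pi,y}$.
\item If $G(y)$ is finite, then $|G(y)|=\sum_\sigma e(\sigma)^2$ and
\[
|E(b)(y)|\le\sum_\sigma\frac{e(\sigma)^2}{|G(y)|}\,\|\sigma(b)\|\qquad(b\in B),
\]
where $\sigma$ runs over the irreducible representations lying over $y$.
\end{enumerate}
\end{lemma}

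\begin{proof}
The algebra $D$ acts nondegenerately by compact operators. This gives the decomposition and the finiteness statements in (a). The sum over one orbit is an invariant subspace, so (a) follows from irreducibility and \eqref{eq:arrow}.

Let $B_y$ be the completion of $C_c(G(y),\Sigma(y))$ in the norm $\sup_\sigma\|\sigma^y(\cdot)\|$, where $\sigma$ runs over all representations of $B$. Taking $\sigma=\lambda_y$ shows that this norm dominates the reduced norm. Restriction to $G(y)$ is a compression, so it extends to a completely positive contraction $\theta:B\to B_y$.

If $\sigma$ is irreducible and lies over $y$, then $\sigma^y(B_y)$ contains all operators on $H_{\sigma,y}$. If two such $\sigma$ have equivalent $\sigma^y$, they share a vector state and are equivalent. Conversely, let $\psi$ be a pure state of $B_y$, and let $(\sigma,\xi)$ be the GNS representation of $\psi\circ\theta$. Then $\xi\in H_{\sigma,y}$, and $\xi$ is cyclic for $\sigma^y$. So $\sigma^y$ is the GNS representation of $\psi$. An operator commuting with $\sigma(B)$ is therefore scalar on $H_{\sigma,y}$, and hence scalar because $\xi$ is cyclic. This proves (b) with $B_y$ in place of the reduced algebra.

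In particular, the quotient $C_r^*(G(y),\Sigma(y))$ of $B_y$ has a nonzero finite-dimensional representation $\rho$. By Fell absorption, $\rho\otimes\overline\rho$ is weakly contained in the untwisted regular representation of $G(y)$. It contains the trivial representation, so $G(y)$ is amenable. Hence $B_y=C_r^*(G(y),\Sigma(y))$, which proves (b).

Finally, $E(b)(y)=\tau(\theta(b))$, where $\tau$ is the canonical trace of $B_y$. Faithfulness of $\tau$ gives (c). For finite $G(y)$, each $\sigma^y$ occurs $e(\sigma)$ times in the regular representation, and this gives (d).
\end{proof}

\section{Excluding stable models}\label{sec:stable}

Let $Q$ be the unitization of $\Gamma_0(Z,\End W)$. Its irreducible representations are the evaluations $\pi_z$, $z\in Z$, and a character $\pi_\infty$. Fix a sequence $(z_n)_{n\ge1}$ in $Z$ all of whose tails are dense. Put
\[
N_n:=\End(W_{z_n})\otimes M_{n!}(\C),
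\qquad
\rho(a):=(\pi_{z_n}(a)\otimes1)_n\in\prod_nN_n\quad(a\in Q).
\]
The map $\rho$ is isometric modulo $\bigoplus_nN_n$. Hence
\[
A=A(X,W):=\rho(Q)+\bigoplus_nN_n
\]
is a separable unital $C^*$-algebra with $A/\bigoplus_nN_n\cong Q$. Its irreducible representations are the coordinate maps $\sigma_n:A\to N_n$ and the $\pi_z$, $z\in Z^+$. All are finite-dimensional.

\begin{proposition}\label{prop:A-trivial}
If $W$ is trivial, then $A\cong C_r^*(G)$ for a second countable principal Hausdorff étale groupoid $G$.
\end{proposition}

\begin{proof}
Trivialize $W$, so that $N_n$ acts on $\ell^2(F_n)$ with $F_n=\{1,2\}\times\{1,\dots,n!\}$. The diagonal elements of $A$ form an algebra $C(Y)$. As a set,
\[
Y=\bigsqcup_nF_n\ \sqcup\ (Z\times\{1,2\})\ \sqcup\ \{\infty\},
\]
and the points of $\bigsqcup_nF_n$ are isolated and dense. The unitary $v\in\prod_nN_n$ that exchanges the indices $1$ and $2$ normalizes $C(Y)$. It induces an involution of $Y$ whose only fixed point is $\infty$.

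Let $G$ be the equivalence relation with classes $F_n$, $\{z\}\times\{1,2\}$ and $\{\infty\}$. Topologize it as the disjoint union of the diagonal, the graph of the involution on $Y\setminus\{\infty\}$, and the discrete set of remaining pairs. This is a second countable Hausdorff étale groupoid. The image of $C_c(G)$ on $\bigoplus_n\ell^2(F_n)$ is spanned by $C(Y)$, by $C_c(Y\setminus\{\infty\})v$ and by the $N_n$. So it is dense in $A$. The regular representations at a dense set of units compute the reduced norm, and thus $C_r^*(G)\cong A$.
\end{proof}

The rest of this section proves a partial converse.

\begin{theorem}\label{thm:stable}
Suppose that $A(X,W)$ is stably isomorphic to a completion $B$ of a twisted Hausdorff étale groupoid $(G,\Sigma)$. Then $\End(W^{\oplus r})$ is a direct sum of line bundles for some $r\ge1$.
\end{theorem}

We regard $B$ as a full hereditary subalgebra of $A\otimes\K$, and keep the notation $\sigma_n$, $\pi_z$ for the amplified representations. For $b\in A\otimes\K$, the function $z\mapsto\|\pi_z(b)\|$ is continuous on $Z^+$, and
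\begin{equation}\label{eq:limits}
\lim_{n\to\infty}\bigl(\|\sigma_n(b)\|-\|\pi_{z_n}(b)\|\bigr)=0,
\qquad
\lim_{z\to\infty}\|\pi_z(b)-1\otimes\pi_\infty(b)\|=0.
\end{equation}
The restrictions of the $\sigma_n$ and $\pi_z$ to $B$, acting on their essential subspaces, list the irreducible representations of $B$ without repetition. Each has the compact operators as its image, so Lemma~\ref{lem:isotropy} applies.

\subsection{Matrix blocks}

Call $y\in G^{(0)}$ a \emph{block point} if some $\sigma_n$ lies over $y$. Block points are dense, because $\bigoplus_n\sigma_n$ is faithful on $D$.

\begin{lemma}\label{lem:block}
If $y$ is a block point, then $G(y)$ is finite, and no $\pi_z$ lies over $y$.
\end{lemma}

\begin{proof}
Let $\sigma_n$ lie over $y$. It maps the ideal $J=B\cap(N_n\otimes\K)$ isomorphically onto $\K(H_{\sigma_n})$. Choose a rank one projection $q\in J$ with range in $H_{\sigma_n,y}$. For $d\in D$ we have $dq=d(y)q$, so $dE(q)=d(y)E(q)$. Thus $E(q)$ vanishes off $y$, while $E(q)(y)>0$ by Lemma~\ref{lem:isotropy}(c). Hence $y$ is isolated.

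Put $p_y=1_{\{y\}}\in D$. The corner $p_yBp_y\cong C_r^*(G(y),\Sigma(y))$ has the nonzero finite-dimensional ideal $p_yJp_y$. So the twisted regular representation of $G(y)$ has a nonzero finite-dimensional subrepresentation. Since its coefficients vanish at infinity, $G(y)$ is finite.

It follows that $\sigma_m(p_y)=0$ for all large $m$. By \eqref{eq:limits} and density of the tails of $(z_m)$, we get $\pi_z(p_y)=0$ for all $z\in Z^+$.
\end{proof}

\begin{lemma}\label{lem:ratio}
There is $C>0$ such that
\[
\frac{e(\sigma_m)}{e(\sigma_n)}\le C\,\frac{m!}{n!}
\]
whenever $\sigma_m$ and $\sigma_n$ lie over a common unit.
\end{lemma}

\begin{proof}
The algebraic ideal of $A\otimes\K$ generated by $C_c(G^{(0)})$ is dense, so it contains the projection $1\otimes e_{11}$. We may therefore write $1\otimes e_{11}=\sum_{i=1}^ka_idb_i$ with a single $d\in C_c(G^{(0)})$. This gives $2\,n!\le k\rank\sigma_n(d)$.

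Choose $d'\in D$ with $d'd=d$, and then $l$ and $a\in M_l(A)$ with $\|a-d'\|<1$. The operator $\sigma_n(a)$ is injective on the range of $\sigma_n(d)$. Hence $\rank\sigma_n(d)\le2l\,n!$. On the other hand,
\[
\rank\sigma_n(d)=e(\sigma_n)\cdot|\{x\in O_{\sigma_n}:d(x)\ne0\}|.
\]
The last factor depends only on the orbit, so $C=kl$ works.
\end{proof}

\subsection{Plancherel weights determine the isotropy}

At a block point, the largest block carries almost all of the Plancherel weight. Continuity of the expectation transfers this to the remaining units.

\begin{proposition}\label{prop:single}
If $\pi_z$ lies over $y$, where $z\in Z^+$, then no other irreducible representation does. Consequently $\pi_z^y$ is an isomorphism
\[
C_r^*(G(y),\Sigma(y))\cong\End(H_{\pi_z,y}).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:block}, $y$ is not a block point. Choose a net of block points $y_i\to y$, and let $n_i$ be the largest $n$ such that $\sigma_n$ lies over $y_i$. Each $O_{\sigma_n}$ is closed and misses $y$, so $n_i\to\infty$. After passing to a subnet, $z_{n_i}$ converges to some $w\in Z^+$.

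Lemmas~\ref{lem:isotropy}(d), \ref{lem:block} and~\ref{lem:ratio} give, for $b\in B$,
\[
|E(b)(y_i)|\le\|\sigma_{n_i}(b)\|+C^2\|b\|\sum_{m<n_i}\Bigl(\frac{m!}{n_i!}\Bigr)^2
\le\|\sigma_{n_i}(b)\|+\frac{C^2\|b\|}{n_i}.
\]
Taking limits and using \eqref{eq:limits}, we obtain
\[
|E(b)(y)|\le\|\pi_w(b)\|.
\]

Suppose that $\pi_{z'}$ lies over $y$ with $z'\ne w$. The kernels of $\pi_w$ and $\pi_{z'}$ in $B$ are distinct maximal ideals. So there is $b\ge0$ with $\pi_w(b)=0$ such that $\pi_{z'}(b)$ is nonzero on $H_{\pi_{z'},y}$. Then $E(b)(y)=0$, contradicting Lemma~\ref{lem:isotropy}(c). Thus $z=w$, and only $\pi_z$ lies over $y$. The last assertion follows from Lemma~\ref{lem:isotropy}(b).
\end{proof}

\subsection{Counting arrows}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Choose $d\in C_c(G^{(0)})$ with $0\le d\le1$, equal to $1$ at one point of $O_{\pi_\infty}$ and to $0$ at the others. Then $f=\pi_\infty(d)$ is a projection of rank $r=e(\pi_\infty)$. By \eqref{eq:limits}, there is $j$ such that
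\[
\|\pi_z(d)-1\otimes f\|<\tfrac14\qquad(z\in X\times\{j\}).
\]
Identify $X\times\{j\}$ with $X$. The spectral projection $P_z$ of $\pi_z(d)$ for $(\frac12,\infty)$ is continuous in $z$ and lies within $\frac12$ of $1\otimes f$. So the ranges $V_z$ form a bundle $V\cong W^{\oplus r}$. Moreover,
\[
V_z=\bigoplus_{y\in Y_z}H_{\pi_z,y},
\qquad
Y_z:=\{y\in O_{\pi_z}:d(y)>\tfrac12\}.
\]

Let $R_z$ be the set of arrows with source and range in $Y_z$. By \eqref{eq:arrow}, each $\gamma\in R_z$ defines a line $\ell_\gamma\subseteq\End(V_z)$. Proposition~\ref{prop:single} shows that $\End(H_{\pi_z,y})$ is the direct sum of the $\ell_\gamma$ with $\gamma\in G(y)$. As $Y_z$ lies in one orbit,
\[
\End(V_z)=\bigoplus_{\gamma\in R_z}\ell_\gamma,
\qquad\text{and so}\qquad
|R_z|=4r^2.
\]
For $h\in C_c(G,\Sigma)$, the $\ell_\gamma$-component of $P_z\pi_z(h)P_z$ has norm $|h(\gamma)|$.

Fix $z_0\in X$. Since $G$ is Hausdorff, the arrows $\gamma\in R_{z_0}$ have pairwise disjoint open neighbourhoods $U_\gamma$. Choose $h_\gamma$ supported in $U_\gamma$ with $h_\gamma(\gamma)\ne0$. The continuous sections
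\[
s_\gamma(z):=P_z\pi_z(h_\gamma)P_z
\]
are nonzero at $z_0$, and hence for $z$ near $z_0$. For such $z$, each of the $4r^2$ disjoint sets $U_\gamma$ meets $R_z$. Since $|R_z|=4r^2$, each contains exactly one arrow of $R_z$, and all arrows occur. Thus the lines $\C s_\gamma(z)$ are exactly the lines $\ell_\delta$, $\delta\in R_z$.

These lines therefore form a $4r^2$-sheeted covering of $X$. It is trivial, and its sheets decompose $\End(V)$ into line bundles.
\end{proof}

\section{Trees and vector bundles}

A \emph{tree} is a nonempty set $T$ of finite sequences of natural numbers that is closed under initial segments. Let $T_n$ be its set of sequences of length $n$, and let $s^-$ be the sequence $s$ with its last entry removed. Identify $S^3$ with $SU(2)$, and put
\[
K_n:=(S^3)^{T_n},
\qquad
\varphi_n:K_n\to K_{n+1},\quad\varphi_n(g)_s:=g_{s^-}.
\]
An empty product is a point, and $K_0=S^3$.

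Let $M_T$ be the mapping telescope: the disjoint union of the $K_n\times[n,n+1]$, with $(g,n+1)$ identified with $(\varphi_n(g),n+1)$. Let $X_T$ be obtained by attaching a $4$-disc to $M_T$ along $K_0\times\{0\}$. Let $W_T$ be obtained by gluing the trivial rank two bundles over the disc and over $M_T$ along the identity map $K_0\to SU(2)$.

\begin{lemma}\label{lem:XT}
The space $X_T$ satisfies the assumptions of Section~\ref{sec:regular}, and every line bundle over $X_T$ is trivial.
\end{lemma}

\begin{proof}
Each $K_n$ is compact, metrizable, simply connected and locally path connected. Let $X^n$ be the union of the disc and the first $n$ cylinders. These spaces are compact and metrizable, and their interiors exhaust $X_T$. Local path connectedness passes to quotients. Each $X^n$ is homotopy equivalent to $K_n$ with a $4$-cell attached, so $X^n$ and $X_T$ are simply connected.

By continuity of integral \v Cech cohomology, $H^1(K_n)=H^2(K_n)=0$. Hence $H^1(X^n)=H^2(X^n)=0$. So a line bundle is trivial over each $X^n$. Two trivializations over $X^n$ differ by a function with a continuous logarithm, which extends to $X^{n+1}$. The trivializations can therefore be chosen compatibly.
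\end{proof}

\begin{proposition}\label{prop:WT}
If $T$ is ill-founded, then $W_T$ is trivial. If $T$ is well-founded, then $\End(W_T^{\oplus r})$ is not a direct sum of line bundles for any $r\ge1$; in particular, $W_T$ does not split.
\end{proposition}

\begin{proof}
Let $b$ be an infinite branch. The coordinate maps $K_n\to SU(2)$, $g\mapsto g_{b|n}$, are compatible with the $\varphi_n$. They extend the gluing map to all of $M_T$, so $W_T$ is trivial.

Now suppose that $\End(W_T^{\oplus r})$ is a sum of line bundles. By Lemma~\ref{lem:XT} it is a trivial vector bundle. Its gluing map is
\[
\kappa:SU(2)\to U(4r^2),\qquad\kappa(g)=(g\otimes\overline g)^{\oplus r^2}.
\]
As the disc is contractible, there is a map $\beta:M_T\to U(4r^2)$ whose restriction to $K_0$ is homotopic to $\kappa$. Pull a generator of $H^3(U(4r^2))$ back along $\beta$, and restrict it to $K_n\times\{n\}$. This gives classes
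\[
x_n\in H^3(K_n)=\bigoplus_{s\in T_n}\Z e_s
\qquad\text{with}\qquad
x_n=\varphi_n^*x_{n+1}.
\]
The representation $g\otimes\overline g$ has Dynkin index $4$, so $x_0=\pm4r^2e_\varnothing\ne0$. Since $\varphi_n^*e_s=e_{s^-}$, every node in the support of $x_n$ has an immediate successor in the support of $x_{n+1}$. Starting from the root, we obtain an infinite branch.
\end{proof}

\section{Proof of the main theorem}

We use the following parametrization; see \cite{FTT} for its equivalence with the other standard ones. Let $\mathcal P$ be the set of $*$-polynomials over $\mathbb Q[i]$, without constant term, in countably many variables. A \emph{code} is a $C^*$-seminorm on $\mathcal P$, and it stands for the corresponding Hausdorff completion. Codes form a closed subset of $\mathbb R^{\mathcal P}$. Trees carry the topology of pointwise convergence.

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
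Let $\Omega$ be the tree of all finite sequences. For trees $F\subseteq T$, forgetting coordinates gives a proper surjection $X_T\to X_F$, along which $W_F$ pulls back to $W_T$. Fix a sequence with dense tails in $X_\Omega\times\N$, and use its image in $X_T\times\N$ to define
\[
A_T:=A(X_T,W_T),\qquad S_T:=S(X_T,W_T).
\]

Pulling back sections identifies $A_T$ with a subalgebra of $A_\Omega$. The maps $X_T\to X_F$, for finite subtrees $F\subseteq T$, separate points. By the Stone--Weierstrass theorem, the union of these $A_F$ is dense in $A_T$. For each finite tree $F$, fix a dense sequence $(a_{F,i})_i$ in $A_F$. Put $a_{F,i}(T)=a_{F,i}$ if $F\subseteq T$, and $a_{F,i}(T)=0$ otherwise. These elements generate $A_T$, and the norm of a polynomial in them depends on finitely many conditions $F\subseteq T$. So the code of $A_T$ depends continuously on $T$. The same argument applies to $S_T$.

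Part (a) follows from Propositions~\ref{prop:WT}, \ref{prop:S} and~\ref{prop:A-trivial}. The full and reduced algebras agree there because the reduced algebras are nuclear \cite[Section~5.6]{BO}. Part (b) follows from Propositions~\ref{prop:WT} and~\ref{prop:S}. The first assertion of (c) follows from Proposition~\ref{prop:WT} and Theorem~\ref{thm:stable}. Since $A_T$ is unital, Lemma~\ref{lem:unital} reduces the second assertion to Theorem~\ref{thm:stable} as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:trees}, the set of ill-founded trees is a Borel preimage of our set. It remains to show that our set is analytic.

We use the theorem of Bice, Clark, Lin and McCormick \cite{BCLM}. A \emph{Cartan semigroup} in a $C^*$-algebra $B$ consists of the following data:
\begin{itemize}
\item a closed $*$-subsemigroup $N$ with dense span, such that $D=C^*(n^*n:n\in N)$ is commutative and contained in $N$;
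\item a conditional expectation $E:B\to D$ with $E(n)n^*\in D$ for all $n\in N$.
\end{itemize}
The theorem says that such data identify $B$ with a completion of a twisted Hausdorff étale groupoid, with $E$ the canonical expectation, and that every $C_r^*(G,\Sigma)$ carries such data. The completion is the reduced one exactly when
\[
\|b\|^2=\sup\{\|E(c^*b^*bc)\|:c\in B,\ \|E(c^*c)\|<1\}\qquad(b\in B).
\]

Given a code for $B$, the pair $(N,E)$ is described by a dense sequence in $N$ and by the values of $E$ on $\mathcal P$. Each of these countably many elements is described by a Cauchy sequence in $\mathcal P$. All the conditions above can be tested on these countable dense sets, so they are Borel conditions on the code and the description. Our set is the projection of the resulting Borel set, and is therefore analytic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
Introduce variables for the intermediate products in $P$. This replaces $P=0$ by a finite system of equations of degree at most two. Homogenize with a new variable $x_0$, add the equation $x_0^2=1$, and multiply by $2$. We obtain a system
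\begin{equation}\label{eq:quadratic}
x^tB_ix=c_i\qquad(i=1,\dots,k),
\end{equation}
with symmetric integer $l\times l$ matrices $B_i$ and integers $c_i$. It is solvable in $\Z^l$ exactly when $P$ has an integer zero.

The third homotopy group of a wedge of $l$ two-spheres is the group of symmetric integer $l\times l$ matrices. Here a matrix is the cup product form obtained by attaching a $4$-cell along the corresponding class. Attach one cell for each $B_i$. The resulting complex $X$ is simply connected, $H^2(X)=\Z^l$, $H^4(X)=\Z^k$, and $x^2=(x^tB_ix)_i$.

Over a $4$-complex, $SU(2)$-bundles are classified by the second Chern class, and every class occurs. Let $W$ be the bundle with second Chern class $-(c_i)_i$. Its determinant is trivial, so it splits exactly when $W\cong L\oplus L^{-1}$ for a line bundle $L$. If $L$ has first Chern class $x$, then $L\oplus L^{-1}$ has second Chern class $-x^2$. Thus $W$ splits if and only if \eqref{eq:quadratic} is solvable. Now apply Proposition~\ref{prop:S} and the unsolvability of Hilbert's tenth problem \cite{Mat}.
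\end{proof}

\section{Sparsity and embeddings}

An operator on $\ell^2(Y)$ is \emph{$k$-sparse} if every row and column of its matrix has at most $k$ nonzero entries. Let $\Sp(Y)$ be the norm closure of the operators that are $k$-sparse for some $k$; this $C^*$-algebra is studied in \cite{Man}. It is the uniform Roe algebra of the largest uniformly locally finite coarse structure on $Y$. So it is the reduced $C^*$-algebra of the associated coarse groupoid, which is principal, Hausdorff and étale \cite{STY,Roe}.

Conversely, a section supported in a bisection acts by a $1$-sparse operator in $\bigoplus_u\lambda_u$. So $C_r^*(G,\Sigma)$ embeds into $\Sp(G)$. Theorem~\ref{thm:embedding} is thus a statement about subalgebras of the algebras $\Sp(Y)$.

\subsection{Uniformly sparse matrix algebras}

The next proof combines Gaussian second quantization \cite{Janson} with the idea of the zig-zag product \cite{RVW}.

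\begin{proposition}\label{prop:sparse}
There are finite sets $Y_n$ and isometries $V_n:\C^n\to\ell^2(Y_n)$ with the following property. For every $\varepsilon>0$ there is $k$ such that $V_nTV_n^*$ is within $\varepsilon$ of a $k$-sparse matrix, for all $n$ and all contractions $T\in M_n(\C)$.
\end{proposition}

\begin{proof}
Let $\mu$ be the standard complex Gaussian measure on $\C^n$. Define an isometry $J:\C^n\to L^2(\mu)$ by $(J\xi)(x)=\sum_j\xi_jx_j$. For a contraction $S$, the Mehler operator
\[
(M_Sf)(x):=\int f\bigl(S^tx+(1-S^t\overline S)^{1/2}y\bigr)\,d\mu(y)
\]
preserves positivity, constants and integrals. It acts as $S^{\otimes a}\otimes\overline S{}^{\otimes b}$ on the Wiener--It\^o chaos of bidegree $(a,b)$, and the chaos of bidegree $(1,0)$ is $J\C^n$. If $a-b\equiv1\pmod4$ and $(a,b)\neq(1,0)$, then $a+b\ge3$. Hence, for $0<\delta<1$,
\begin{equation}\label{eq:mehler}
\Bigl\|JTJ^*-\frac1{4\delta}\sum_{j=0}^3i^{-j}M_{\delta i^jT}\Bigr\|\le\delta^2.
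\end{equation}

Partition $\C^n$ into $m$ sets of equal measure, and identify the step functions with $\C^m$. For a suitable partition there is an isometry $J':\C^n\to\C^m$ with $\|J'-J\|\le1/n$. The compression of each $M_S$ to $\C^m$ is a doubly stochastic matrix. By Birkhoff's theorem, for all large $L$, every doubly stochastic $m\times m$ matrix is within $1/n$ of an average $\frac1L\sum_{l=1}^LP_l$ of permutation matrices.

There are absolute constants $\Delta$ and $\lambda<1$ and arbitrarily large $\Delta$-regular expander graphs whose normalized adjacency matrix $\alpha$ satisfies $\|\alpha-q\|\le\lambda$. Here $q$ is the projection onto the constant unit vector $\eta$. Take $L$ to be the number of vertices of a large such graph, and put
\[
Y_n:=\{1,\dots,m\}\times\{1,\dots,L\},\qquad V_n\xi:=J'\xi\otimes\eta.
\]
Then $V_nTV_n^*=J'TJ'^*\otimes q$, and
\[
\Bigl(\frac1L\sum_lP_l\Bigr)\otimes q=(1\otimes q)\Bigl(\sum_lP_l\otimes e_{ll}\Bigr)(1\otimes q).
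\]
The middle factor on the right is a permutation matrix, and $q$ is within $\lambda^t$ of the $\Delta^t$-sparse matrix $\alpha^t$. Compressing \eqref{eq:mehler} to $\C^m$, we conclude that $V_nTV_n^*$ is within
\[
\delta^2+\frac2n+\frac1\delta\Bigl(\frac1n+2\lambda^t\Bigr)
\]
of a $4\Delta^{2t}$-sparse matrix. Choose $\delta$, then $t$, so that this is less than $\varepsilon$ for all large $n$. For the finitely many remaining $n$, enlarge $k$ to exceed $|Y_n|$.
\end{proof}

\subsection{An algebra that does not embed}

The following argument is a variant of the spreading operator of \cite{BGP} that works in an arbitrary representation.

\begin{lemma}\label{lem:spread}
The algebra $\ell^\infty(\N,M_{2^\infty})$ does not embed into any $\Sp(Y)$.
\end{lemma}

\begin{proof}
Suppose that it is a subalgebra of $\Sp(Y)$. Choose a unit vector $\xi_n$ in the range of the unit of the $n$-th copy of $M_{2^\infty}$. Let $\eta_n$ be a truncation of $\xi_n$ to $s_n<\infty$ coordinates with $\|\xi_n-\eta_n\|<\frac14$.

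Fix $n$, and take a unital copy of $M_N(\C)$ in the $n$-th copy of $M_{2^\infty}$. It contains orthogonal projections $q_1,\dots,q_N$, summing to its unit, such that $\zeta_j=q_j\xi_n$ has $\|\zeta_j\|^2=1/N$. Indeed, one can use the Fourier transform of an eigenbasis for the density matrix of the vector state. Bessel's inequality gives $\sum_j|\zeta_j(y)|^2\le1/N$ for all $y\in Y$. For independent random signs $\epsilon_j$,
\[
\mathbb E\Bigl\|\sum_j\epsilon_j\zeta_j\Bigr\|_4^4\le3\sum_y\Bigl(\sum_j|\zeta_j(y)|^2\Bigr)^2\le\frac3N.
\]
Taking $N$ large, we find a contraction $u_n=\sum_j\epsilon_jq_j$ with $\|u_n\xi_n\|_\infty^2\le1/(4ns_n)$.

Put $u=(u_n)_n$, and choose a $k$-sparse $R$ with $\|u-R\|<\frac14$. For $n\ge k$, the vector $R\eta_n$ is supported on at most $ns_n$ points, and $\|u\xi_n-R\eta_n\|<\frac12$. But the unit vector $u\xi_n$ has norm at most $\frac12$ on any set of that size. So its distance from $R\eta_n$ is at least $\sqrt3/2$, a contradiction.
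\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
Let $H=\bigoplus_{i\in I}\C^{n_i}$ and $Y=\bigsqcup_iY_{n_i}$, and put $V=\bigoplus_iV_{n_i}$. By Proposition~\ref{prop:sparse}, the injective $*$-homomorphism $T\mapsto VTV^*$ sends $\prod_iM_{n_i}(\C)$ into $\Sp(Y)$. It also sends $\K(H)$ into $\Sp(Y)$.

A separable quasidiagonal $C^*$-algebra has a faithful representation that is block diagonal modulo compact operators, with finite-dimensional blocks \cite[Chapter~7]{BO}. So it embeds. A finite von Neumann algebra of type~I has the form $\prod_nM_n(C(\Omega_n))$. It embeds into a product of matrix algebras by point evaluations, and hence into some $\Sp(Y)$.

Any other von Neumann algebra has a nonzero summand that is properly infinite or of type~II$_1$. It then has infinitely many nonzero orthogonal projections whose corners contain $M_{2^\infty}$ unitally. So it contains $\ell^\infty(\N,M_{2^\infty})$, and Lemma~\ref{lem:spread} applies.
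\end{proof}

\section{Open questions}

\begin{enumerate}[label=\rm(\arabic*)]
\item Is the existence of a groupoid model, or of a Cartan subalgebra, complete analytic among separable \emph{simple} $C^*$-algebras?

\item Does the stable assertion of Theorem~\ref{thm:trees}(c) have an analogue for non-Hausdorff or non-étale groupoids?

\item Does every separable $C^*$-algebra embed into the reduced $C^*$-algebra of a twisted étale groupoid?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{BBFVW} F.~Baudier, B.~M. Braga, I.~Farah, A.~Vignati and R.~Willett, \emph{Embeddings of von Neumann algebras into uniform Roe algebras and quasi-local algebras}, J. Funct. Anal. \textbf{286} (2024).

\bibitem{BCLM} T.~Bice, L.~O. Clark, Y.-F. Lin and K.~McCormick, \emph{Cartan semigroups and twisted groupoid $C^*$-algebras}, J. Funct. Anal. \textbf{289} (2025).

\bibitem{BO} N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

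\bibitem{BGP} A.~Buss, L.~F. Garcia and T.~Pacheco, \emph{$B(H)$ is not a twisted groupoid $C^*$-algebra}, arXiv:2603.21946.

\bibitem{BGP2} A.~Buss, L.~F. Garcia and T.~Pacheco, \emph{Von Neumann algebras as reduced twisted groupoid $C^*$-algebras}, arXiv:2609.10835.

\bibitem{BS} A.~Buss and A.~Sims, \emph{Opposite algebras of groupoid $C^*$-algebras}, Israel J. Math. \textbf{244} (2021).

\bibitem{CKMVW} M.~\v Cadek, M.~Kr\v c\'al, J.~Matou\v sek, L.~Vok\v r\'inek and U.~Wagner, \emph{Extendability of continuous maps is undecidable}, Discrete Comput. Geom. \textbf{51} (2014).

\bibitem{ES} S.~Evington and P.~Sibbel, \emph{Every classifiable simple $C^*$-algebra has a $C^*$-diagonal}, arXiv:2611.04648.

\bibitem{FTT} I.~Farah, A.~S. Toms and A.~T\"ornquist, \emph{Turbulence, orbit equivalence, and the classification of nuclear $C^*$-algebras}, J. Reine Angew. Math. \textbf{688} (2014).

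\bibitem{FTT2} I.~Farah, A.~S. Toms and A.~T\"ornquist, \emph{The descriptive set theory of $C^*$-algebra invariants}, Int. Math. Res. Not. (2013).

\bibitem{IR} N.~A. Ivanov and A.~I. Raad, \emph{Every classifiable stably finite $C^*$-algebra has an untwisted étale groupoid model}, arXiv:2611.16079.

\bibitem{Janson} S.~Janson, \emph{Gaussian Hilbert spaces}, Cambridge Univ. Press, 1997.

\bibitem{Kechris} A.~S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{Li} X.~Li, \emph{Every classifiable simple $C^*$-algebra has a Cartan subalgebra}, Invent. Math. \textbf{219} (2020).

\bibitem{LR} X.~Li and J.~Renault, \emph{Cartan subalgebras in $C^*$-algebras. Existence and uniqueness}, Trans. Amer. Math. Soc. \textbf{372} (2019).

\bibitem{Man} V.~Manuilov, \emph{On the $C^*$-algebra of matrix-finite bounded operators}, J. Math. Anal. Appl. \textbf{475} (2019).

\bibitem{Mat} Yu.~V. Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

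\bibitem{McG} C.~A. McGibbon, \emph{Phantom maps}, in Handbook of algebraic topology, North-Holland, 1995.

\bibitem{Ozawa} N.~Ozawa, \emph{Embeddings of matrix algebras into uniform Roe algebras and quasi-local algebras}, arXiv:2310.03677.

\bibitem{RVW} O.~Reingold, S.~Vadhan and A.~Wigderson, \emph{Entropy waves, the zig-zag graph product, and new constant-degree expanders}, Ann. of Math. \textbf{155} (2002).

\bibitem{Ren80} J.~Renault, \emph{A groupoid approach to $C^*$-algebras}, Lecture Notes in Math. 793, Springer, 1980.

\bibitem{Ren08} J.~Renault, \emph{Cartan subalgebras in $C^*$-algebras}, Irish Math. Soc. Bull. \textbf{61} (2008).

\bibitem{Roe} J.~Roe, \emph{Lectures on coarse geometry}, Amer. Math. Soc., 2003.

\bibitem{STY} G.~Skandalis, J.-L. Tu and G.~Yu, \emph{The coarse Baum--Connes conjecture and groupoids}, Topology \textbf{41} (2002).

\end{thebibliography}

\end{document}
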